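\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\hbc}{\overline{\mathcal{T}}^{h}}
\newcommand{\hbd}{\partial\overline{\mathcal{T}}^{h}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The shape of the horoboundary of the Teichm\"uller metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a formula for every horofunction of the Teichm\"uller metric, for a closed surface with marked points whose Teichm\"uller space has complex dimension $n\ge2$. We deduce that the projection from the horoboundary to the visual boundary is a homotopy equivalence. Its fibers are contractible, and each depends only on the number of indecomposable components of a measured foliation. We also show that every nonempty open subset of the horoboundary has dimension between $n^2+2n-1$ and $n^2+6n-2$, and that the horofunction compactification is neither locally connected nor contractible. In particular, it is not a ball.
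\end{abstract}

\maketitle

\section{Introduction}

A proper metric space can be compactified by sending each point to its distance function, normalized to vanish at a basepoint, and taking the closure. Let $S$ be a closed oriented surface of genus $g$ with $p$ marked points. We assume throughout that
\[n=3g-3+p\ge2,\]
and write $\hbc$ for this compactification of $\T=\T(S)$ with the Teichm\"uller metric. Liu--Su \cite{LiuSu} and Walsh \cite{Walsh} identified $\hbc$ with the Gardiner--Masur compactification \cite{GM}. The points of the horoboundary $\hbd$ can thus be seen as functions on the space $\MF$ of measured foliations, namely as limits of rescaled square roots of extremal length.

Several families of such limits are known. Gardiner--Masur found the functions $i(V,\cdot)$, which form a copy of Thurston's sphere. Walsh computed the limits of geodesic rays, which are the Busemann points, and Miyachi \cite{Miyachi} showed that there are other points. Fortier Bourque \cite{FB} computed limits along Dehn multitwists, and Liu--Shi \cite{LiuShi} studied limits along general mapping class group orbits.

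The global picture is due to Azemar \cite{Az}. He constructed a continuous surjection $\Pi$ from $\hbc$ to the visual compactification, which is a closed ball of dimension $2n$. He proved that its fibers are path connected, that Thurston's sphere gives a section over the boundary, and that Busemann points are not dense. Azemar--Fortier Bourque \cite{AFB} then proved that Busemann points are nowhere dense, and pointed out that it was still unknown whether $\hbc$ is a closed ball. In this paper we determine the points of $\hbd$, the fibers of $\Pi$ and the homotopy type of $\hbd$, and we show that $\hbc$ is not a ball.

\subsection{A formula for the horofunctions}

A \emph{multicurve} is an ordered family of disjoint, pairwise non-isotopic essential simple closed curves. For $r\le n$, let $\Pt_r$ be the closure in $\MF^r$ of the set of weighted multicurves $(w_1\gamma_1,\dots,w_r\gamma_r)$ with $w_j\ge0$. Given a possibly empty multicurve $A$, we regard the ends of $S\setminus A$ as punctures. A point $Z\in\T(S\setminus A)$ is then a noded surface, and $\ext_Z$ denotes the sum of the extremal lengths on its components.

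\begin{theorem}\label{th:formula}
A nonzero function $f\colon\MF\to[0,\infty)$ is a positive multiple of a point of $\hbd$ if and only if it has the form
\begin{equation}\label{eq:formula}
f(F)^2=\ext_Z\Big(\sum_{l=1}^r i(G_l,F)\,W_l\Big)+\sum_{j=1}^s i(G_{r+j},F)^2 .
\end{equation}
Here $Z\in\T(S\setminus A)$ for a multicurve $A$ with $s\ge0$ components, $W_1,\dots,W_r$ are the indecomposable components of a possibly zero measured foliation on $S\setminus A$, and $(G_1,\dots,G_{r+s})\in\Pt_{r+s}$.
\end{theorem}

Walsh's formula has this form with $r=0$, and Fortier Bourque's with $s=0$. The closest earlier result is that of Liu--Shi \cite{LiuShi}, who proved that projective limits of mapping classes have the form $\sum_l i(E_l,\cdot)F_l$. Theorem \ref{th:formula} covers sequences that leave every compact subset of moduli space as well, and says which data occur. The set $\Pt_r$ is purely topological. For $n=2$ it consists of all tuples of foliations with zero intersection numbers, but for larger $n$ we do not describe it by inequalities.

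\subsection{The projection to the visual boundary}

Write $\R_+=[0,\infty)$. Let $\Nm_r$ be the closure, under locally uniform convergence, of the set of functions on $\R_+^r$ of the form
\[x\mapsto\ext_Y\Big(\sum_j x_jU_j\Big)^{1/2},\qquad Y\in\T,\quad U\in\Pt_r .\]
For a vector $h$ with positive entries summing to $1$, put
\[\Nm_r(h)=\{N\in\Nm_r : N(h)=1\text{ and }N(x)\ge x_1+\dots+x_r\text{ for all }x\}.\]
We identify the visual boundary with the set of unit area quadratic differentials $q$ at the basepoint, and write $V(q)$ and $H(q)$ for the vertical and horizontal foliations.

\begin{theorem}\label{th:fibers}
Let $V_1,\dots,V_r$ be the indecomposable components of $V(q)$, and let $h_j=i(V_j,H(q))$. The map
\[N\mapsto N\big(i(V_1,\cdot),\dots,i(V_r,\cdot)\big)\]
is a homeomorphism from $\Nm_r(h)$ onto $\Pi^{-1}(q)$. Up to homeomorphism, this fiber depends only on $S$ and $r$.
\end{theorem}

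For instance, a minimal foliation with three ergodic components has the same fiber as a multicurve with three components. The next result strengthens the path connectedness of the fibers and of the horoboundary \cite[Proposition 3.11 and Theorem 1.13]{Az}.

\begin{theorem}\label{th:homotopy}
There is a strong deformation retraction of $\hbd$ onto Thurston's sphere that preserves each fiber of $\Pi$. Hence every fiber is contractible, and $\Pi\colon\hbd\to S^{2n-1}$ is a homotopy equivalence.
\end{theorem}

\subsection{Dimension and local structure}

Although the horoboundary has the homotopy type of a sphere, its dimension is larger than that of Teichm\"uller space itself.

\begin{theorem}\label{th:dimension}
The topological dimension of every nonempty open set $O\subset\hbd$ satisfies
\[n^2+2n-1\le\dim O\le n^2+6n-2 .\]
\end{theorem}

The lower bound for fibers in \cite[Theorem 6.10]{Az} is linear in $n$, and we know of no earlier proof that $\hbd$ is finite dimensional. By \cite[Corollary 6.9]{Az}, the closure of the Busemann points meets each fiber in dimension at most $n(n-1)/2$. This closure therefore has dimension at most $n(n-1)/2+2n-1$, and Theorem \ref{th:dimension} recovers the theorem of Azemar--Fortier Bourque in a quantitative form. We expect the lower bound to be the exact dimension, but we have not proved this.

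\begin{theorem}\label{th:notball}
The compactification $\hbc$ has the \v Cech cohomology of a point. However, it is not locally connected, and Thurston's sphere is nonzero in the singular homology group $H_{2n-1}(\hbc;\mathbb Z)$. In particular, $\hbc$ is not contractible.
\end{theorem}

\subsection{Outline of the paper}
Section \ref{se:background} collects background. In Section \ref{se:multicurves} we study the sets $\Pt_r$ and show how to read the coefficients of a foliation from intersection numbers with disjoint curves. Section \ref{se:formula} contains an asymptotic formula for extremal length near a noded surface and the proof of Theorem \ref{th:formula}. We describe and contract the fibers in Section \ref{se:fibers}, bound the dimension in Section \ref{se:dimension}, and prove Theorem \ref{th:notball} in Section \ref{se:topology}. Surfaces with boundary, which are also considered in \cite{Az}, are not treated here.

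\section{Background on Teichm\"uller spaces}\label{se:background}

\subsection{Measured foliations}
We include $0$ in $\MF$. Foliations with pairwise zero intersection numbers can be added. Every foliation is a sum of at most $n$ indecomposable components, which are weighted curves or ergodic measures on minimal domains. If $V_1,\dots,V_r$ are the components of $V$, we use the following results.
\begin{enumerate}
\item[(F1)] The tuple $(V_1,\dots,V_r)$ belongs to $\Pt_r$. This is Lenzhen--Masur's \cite[Theorem C]{LM}, applied in each minimal domain.
\item[(F2)] For each $l$ and $\varepsilon>0$ there is a curve $\delta$ with $i(V_l,\delta)>0$ and $i(V_j,\delta)<\varepsilon\, i(V_l,\delta)$ for all $j\ne l$ \cite[Lemma 6.3]{WalshTh}.
\item[(F3)] If $i(G,\cdot)\le C\,i(V,\cdot)$, then $G$ is a nonnegative combination of the $V_j$ \cite[Lemma 6.4]{WalshTh}.
\end{enumerate}
Write $T_\gamma$ for the Dehn twist about $\gamma$. For a multicurve $(\gamma_j)$ and weights $w_j\ge0$,
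\begin{equation}\label{eq:twist}
\frac1k\prod_jT_{\gamma_j}^{\lfloor kw_j\rfloor}F\longrightarrow\sum_jw_j\,i(\gamma_j,F)\,\gamma_j\qquad(k\to\infty).
\end{equation}

A pants decomposition $P=(P_1,\dots,P_n)$ gives Dehn--Thurston coordinates $(m_j,t_j)$ on $\MF$, with $m_j=i(P_j,\cdot)$ and $(0,t)$ identified with $(0,-t)$; see \cite{PH}. If $m_j(F)=0$, then $|t_j(F)|$ is the weight of $P_j$ in $F$. The twist $T_{P_j}$ adds $m_j$ to $t_j$. We need three standard properties.
\begin{enumerate}
\item[(D1)] The intersection number is Lipschitz on compact sets, in these coordinates and in train track coordinates \cite{Rees,LuoStong}.
\item[(D2)] Adding $\tau$ to $t_j(F)$ changes $i(F,G)$ by at most $|\tau|\,m_j(G)$.
\item[(D3)] There is a constant $C$ such that any two curves $\gamma,\gamma'$ crossing $P_j$ satisfy
\[\big|t_j(\gamma)/m_j(\gamma)-t_j(\gamma')/m_j(\gamma')\big|\le i(\gamma,\gamma')+C.\]
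\end{enumerate}
Property (D2) holds because the new foliation is a smoothing of the union of $F$ and $|\tau|P_j$. For (D3), fix a hyperbolic metric. Up to a bounded error, $t_j/m_j$ is the winding number of each strand of the geodesic in the collar of $P_j$, and strands whose winding numbers differ by $d$ cross at least $d-1$ times; compare \cite[Section 3]{Minsky}.

\subsection{The Gardiner--Masur compactification}
Write $\|F\|_X=\ext_X(F)^{1/2}$. By \cite{GM},
\begin{equation}\label{eq:duality}
\|F\|_X=\max\{i(F,G):\|G\|_X\le1\}.
\end{equation}
For a weighted multicurve, $\|\sum x_j\gamma_j\|^2_X$ is the infimum of $\sum x_j^2/\mu_j$, where the $\mu_j$ are the moduli of disjoint annuli about the $\gamma_j$ \cite{Strebel}. These two descriptions show that every $N\in\Nm_r$ is convex, nondecreasing and homogeneous, and that $N^2$ is a concave function of $(x_1^2,\dots,x_r^2)$. In particular, pointwise limits of such functions are locally uniform.

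Fix a basepoint $o\in\T$. We identify $\hbc$ with the closure of the functions $e^{-d(o,X)}\|\cdot\|_X$ in $C(\MF)$. Every element has maximum $1$ on $\{\|F\|_o=1\}$, and the horofunction associated to $f$ is $X\mapsto\log\sup_F f(F)/\|F\|_X$ \cite{Walsh}. Let
\[\Cone=\{\lambda f:\lambda\ge0,\ f\in\hbd\}.\]
This closed cone consists of the limits of functions $\lambda_k\|\cdot\|_{X_k}$ with $\lambda_k\to0$.

The fiber $\Pi^{-1}(q)$ consists of the horofunctions with value $-t$ at time $t$ along the geodesic determined by $q$ \cite[Section 3]{Az}. In the notation of Theorem \ref{th:fibers}, every $f\in\Pi^{-1}(q)$ satisfies
\begin{equation}\label{eq:bounds}
\sum_j i(V_j,\cdot)\le f\le\Big(\sum_j i(V_j,\cdot)^2/h_j\Big)^{1/2},
\end{equation}
and both bounds belong to $\Pi^{-1}(q)$ \cite[Propositions 6.3 and 6.5]{Az}. Conversely, any $f\in\Cone$ satisfying \eqref{eq:bounds} lies in $\Pi^{-1}(q)$. Indeed, its maximum on the unit sphere is $1$, and its horofunction is squeezed between those of the two bounds.

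\section{Approximating foliations by multicurves}\label{se:multicurves}

\subsection{Symmetries of the set of approximable tuples}
A nonnegative matrix acts on tuples of mutually non-intersecting foliations by taking linear combinations. We show that $\Pt_r$ is preserved by a semigroup with nonempty interior. The first part of the lemma is an ordered analogue of the density of orbits of Jenkins--Strebel simplices in \cite{AFB}.

\begin{lemma}\label{le:moves}
\begin{enumerate}
\item For any pants decomposition $P$, the tuples $(w_j\,\varphi P_j)_j$ with $w_j>0$ and $\varphi\in\MCG(S)$ are dense in $\Pt_n$.
\item Every element of $\Pt_r$ is a limit of weighted multicurves whose weights tend to $0$.
\item If $Q$ is a real $r\times r$ matrix with nonnegative off-diagonal entries, then $e^Q\Pt_r\subset\Pt_r$, and $N\circ e^Q\in\Nm_r$ for all $N\in\Nm_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
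Padding with zeros, we may assume $r=n$. Let $O(P)$ be the closure of the set in (1). Suppose $P'$ is obtained from $P$ by replacing one curve $P_j$ with another curve $P_j'$. The twist about $P_j'$ fixes the other curves, and
\[k^{-1}T_{P_j'}^kP_j\to i(P_j,P_j')P_j'.\]
Hence $O(P')\subset O(P)$, and by symmetry they are equal. Applying this approximation to each entry in turn proves (2).

Such replacements lead from $P$ to any other pants decomposition, in some order \cite{HT}. It remains to permute the curves. Suppose $P_1$ and $P_2$ border a common pair of pants. They lie in one component of the complement of the other curves, which is a five-holed sphere or a two-holed torus. The curve graphs of these surfaces are isomorphic \cite{Luo}, and each edge lies in a pentagon. So this component contains curves $a_1=P_1$, $a_2=P_2$, $a_3,a_4,a_5$, two of which are disjoint exactly when they are cyclically consecutive. The replacements
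\[(a_1,a_2)\to(a_3,a_2)\to(a_3,a_4)\to(a_5,a_4)\to(a_5,a_1)\to(a_2,a_1)\]
transpose $P_1$ and $P_2$. Since $S$ is connected, these transpositions generate all permutations, proving (1).

Now twist the pants decomposition $(a_4,a_5,P_3,\dots,P_n)$ about $P_1$ and $P_2$. The curve $a_4$ crosses both, while $a_5$ crosses only $P_2$. By \eqref{eq:twist}, after rescaling the entries separately, we obtain
\[(w_1P_1+\tau w_2P_2,\ w_2P_2,\dots,w_nP_n)\in\Pt_n\]
for all $w_j>0$ and $\tau\ge0$. The same holds for $\varphi P$. By (1) and continuity, $\Pt_n$ is preserved by adding $\tau$ times the second entry to the first. It is also preserved by permutations and by nonnegative diagonal matrices. By the Lie product formula, $e^Q$ is a limit of products of such matrices. The statement about $\Nm_r$ follows by applying this to the transpose of $Q$.
\end{proof}

The elementary, diagonal and permutation matrices just used generate a dense set of nonnegative $2\times2$ matrices. With (F1), this justifies the remark about $n=2$ in the introduction.

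\subsection{Reading the coefficients of a foliation}

\begin{lemma}\label{le:dense}
Let $V_1,\dots,V_r$ be the indecomposable components of $V$. The map $x(F)=(i(V_j,F))_j$ has dense image in $\R_+^r$.
\end{lemma}

\begin{proof}
We use the standard relation between traces and smoothings. Let $\gamma,\gamma'$ be integrally weighted multicurves in geodesic position. Apply the identity $\operatorname{tr}(a)\operatorname{tr}(b)=\operatorname{tr}(ab)+\operatorname{tr}(ab^{-1})$ at every crossing. This expresses the product of the traces of all components of $\gamma$ and $\gamma'$ as a signed sum of the corresponding products for the smoothings $\sigma$ of $\gamma\cup\gamma'$.

Evaluate on hyperbolic metrics converging to $V$ in Thurston's compactification. Comparing exponential growth rates gives a smoothing with $i(V,\sigma)\ge i(V,\gamma)+i(V,\gamma')$. Every smoothing satisfies $i(V_j,\sigma)\le i(V_j,\gamma)+i(V_j,\gamma')$ for each $j$, so $x(\sigma)=x(\gamma)+x(\gamma')$. The closure of the image of $x$ is therefore a convex cone. It contains the coordinate axes by (F2).
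\end{proof}

In a minimal domain, the curves in (F2) can be chosen disjoint.

\begin{lemma}\label{le:duals}
Let $W_1,\dots,W_r$ be projectively distinct ergodic measures on a minimal domain, and let $\varepsilon>0$. The domain contains disjoint curves $\delta_1,\dots,\delta_r$ with $i(W_l,\delta_l)>0$ and
\[\sum_{j\ne l}i(W_j,\delta_l)\le\varepsilon\, i(W_l,\delta_l).\]
\end{lemma}

\begin{proof}
Assume $\varepsilon<1/(4r)$. On a transverse arc $I$, the $W_l$ induce mutually singular non-atomic measures $\nu_l$ of full support. By the differentiation theorem for measures on the line, there are $d>0$ and sets $E_l\subset I$ with $\nu_l(E_l)>0$ such that
\begin{equation}\label{eq:ratio}
\sum_{j\ne l}\nu_j(J)\le\varepsilon\,\nu_l(J)
\end{equation}
for every interval $J$ of length at most $d$ that meets $E_l$. Around distinct density points of the $E_l$, choose disjoint closed intervals $I_l$ of length at most $d$, with a common mass $\nu_l(I_l)=\eta$ and with $\nu_l(I_l\cap E_l)\ge\eta/2$.

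Follow each leaf leaving the positive side of $I_l$ until it crosses $I_l$ in the same direction or meets another $I_j$. First return maps are injective and preserve the measures. So the leaves ending on another $I_j$ have $\nu_l$-measure at most
\[2\sum_{j\ne l}\nu_l(I_j)\le2r\varepsilon\eta<\eta/2.\]
Hence some leaf segment $\sigma_l$ runs from a point $y\in I_l\cap E_l$ to a point $y'\in I_l$, has the same direction at both ends, and avoids the other $I_j$. The sets $\sigma_l\cup I_l$ are pairwise disjoint, since if two leaf segments overlap then one contains an endpoint of the other.

Close up $\sigma_l$ with $J=[y,y']$ and tilt it slightly. This gives an immersed closed transversal with $W_j$-measure $\nu_j(J)$ for every $j$. Smooth its self-crossings so that it stays transverse to the leaves. The result is a union of simple closed transversals with the same total measures. By \eqref{eq:ratio}, one of them satisfies the required inequality for its transverse measures. These measures are its intersection numbers, because it is transverse \cite[Expos\'e 5]{FLP}.
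\end{proof}

Closed components need not have disjoint duals. Their coefficients are read from twisting instead.

\begin{lemma}\label{le:coefficients}
For $a$ in a countable set, let $F_{a,k}=\lambda_{a,k}\gamma_{a,k}$ be a sequence of weighted curves with $\lambda_{a,k}\to0$ as $k\to\infty$. Assume that $i(\gamma_{a,k},\gamma_{a',k})$ is bounded in $k$ for each pair $a,a'$.
\begin{enumerate}
\item If $m_j(F_{a,k})\to0$ for all $a$, there are integers $w_k$ such that $t_j(F_{a,k})-w_km_j(F_{a,k})\to0$ for all $a$.
\item Suppose $F_{a,k}\to\sum_lg_{al}W_l$ for all $a$, where the $W_l$ are the indecomposable components of a foliation. Then there are weighted multicurves $(D_{l,k})_l$ with $i(D_{l,k},F_{a,k})\to g_{al}$ for all $a$ and $l$. If $W_l$ is a weighted curve, $D_{l,k}$ is a multiple of it.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the indices. Let $w_k$ be the integer part of $t_j/m_j$ for the first $\gamma_{a,k}$ that crosses $P_j$, or $0$ if there is none. By (D3), there are constants $C_a$ with
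\[|t_j(F_{a,k})-w_km_j(F_{a,k})|\le C_a\,m_j(F_{a,k})+\lambda_{a,k},\]
where the last term covers the case $\gamma_{a,k}=P_j$. This proves (1).

For (2), use a pants decomposition containing the closed components. If $W_l=cP_j$, then $m_j(F_{a,k})\to0$ and $|t_j(F_{a,k})|\to cg_{al}$. By (1), we can take $D_{l,k}=|w_k|P_j/c$.

For the other components take the curves of Lemma \ref{le:duals}, weighted so that $i(W_l,\delta_l)=1$. Then
\[\lim_ki(\delta_l,F_{a,k})=g_{al}+O(\varepsilon\max_jg_{aj}).\]
Letting $\varepsilon$ tend to $0$ slowly enough with $k$ gives the $D_{l,k}$. All these curves are disjoint, and their intersection numbers with the $W_l$ show that they are distinct.
\end{proof}

\section{The horofunctions of the Teichm\"uller metric}\label{se:formula}

We begin with a supply of boundary points.

\begin{proposition}\label{pr:supply}
If $N\in\Nm_r$ and $G\in\Pt_r$, then $N(i(G_1,\cdot),\dots,i(G_r,\cdot))\in\Cone$.
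\end{proposition}

\begin{proof}
We may assume $r=n$. Fix a pants decomposition $P$. Consider the tuples $U\in\Pt_n$ such that, for every $Y\in\T$, the function
\[F\mapsto\Big\|\sum_ji(P_j,F)U_j\Big\|_Y\]
lies in $\Cone$. This set is closed and invariant under $\MCG(S)$. It contains every $(w_jP_j)_j$ by \eqref{eq:twist}, as observed by Fortier Bourque \cite{FB}. By Lemma \ref{le:moves}(1), it is all of $\Pt_n$. Since $P$ was arbitrary and $\Cone$ is closed, the proposition follows by taking limits.
\end{proof}

\subsection{Extremal length near a noded surface}

Let $A=(\alpha_1,\dots,\alpha_s)$ and $Z\in\T(S\setminus A)$. On each side of each node choose a local coordinate $\zeta$, so that the disks $|\zeta|<2$ are disjoint and avoid the marked points. For $M=(M_1,\dots,M_s)$, let $Z(M)$ be obtained by removing the disks $|\zeta|<1$ and inserting the cylinders $(\R/\mathbb Z)\times[0,M_j]$. Their coordinate $z$ satisfies $\zeta=e^{2\pi\ii z}$ at the lower end. We mark these surfaces so that changing $M$ stretches the cylinders vertically.

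Every sequence $(X_k)$ in $\T$ has a subsequence for which there are $A$, $Z$, numbers $M_{j,k}\to\infty$ and mapping classes $\varphi_k$ with
\begin{equation}\label{eq:plumb}
d\big(X_k,\varphi_kZ(M_k)\big)\to0 .
\end{equation}
This follows from compactness of the Deligne--Mumford space and plumbing coordinates \cite{Masur}. Indeed, a small deformation of $Z$ supported away from the nodes, and a bounded twist in a long cylinder, are both undone by maps with dilatation close to $1$.

Use Dehn--Thurston coordinates with $P_j=\alpha_j$ for $j\le s$. Let $F'$ denote the foliation obtained from $F$ by setting $t_j=0$ for $j\le s$. The next result is an asymptotically exact version of an estimate of Minsky \cite{Minsky}.

\begin{proposition}\label{pr:thin}
Suppose $M_{j,k}\to\infty$ for all $j$, and $\|F_k\|_{Z(M_k)}$ is bounded. Along a subsequence, $F_k'$ converges to a foliation $F^0$ on $S\setminus A$, and
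\[\|F_k\|^2_{Z(M_k)}=\|F^0\|_Z^2+\sum_{j=1}^s\Big(M_{j,k}\,m_j(F_k)^2+\frac{t_j(F_k)^2}{M_{j,k}}\Big)+o(1).\]
\end{proposition}

\begin{proof}
Denote the right hand side, without the error term, by $R(F_k)$. Let $q_k$ be the differential on $Z(M_k)$ with vertical foliation $F_k$, so that its area $\|q_k\|$ is the left hand side. We omit the index $k$ from $M_j$ and from the following coefficients.

In the $j$th cylinder write $q_k=(a_j+v_j(z))\,dz^2$, where $v_j$ has mean zero on horizontal circles. The bound on the area and Cauchy's estimates give
\[|a_j|M_j\le C,\qquad|v_j(z)|\le C\big(e^{-2\pi\im z}+e^{-2\pi(M_j-\im z)}\big).\]
Along a subsequence, $q_k$ converges away from the nodes to an integrable differential $q$ on $Z$. The exponential decay of $v_j$ implies
\begin{equation}\label{eq:area}
\|q_k\|=\|q\|+\sum_j|a_j|M_j+o(1).
\end{equation}

An intersection number $i(F_k,\delta)$ is at most the integral of $|\re\sqrt{q_k}|$ over any representative of $\delta$. Also, $\sqrt{a_j+v_j}$ is within $|v_j|^{1/2}$ of $\pm\sqrt{a_j}$. Integrating over the middle circle gives
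\[m_j(F_k)\le|\re\sqrt{a_j}|+Ce^{-\pi M_j/2}\qquad(j\le s).\]
For a curve $\delta$ in $S\setminus A$ we get $\limsup i(F_k,\delta)\le i(V(q),\delta)$. In particular, all the $m_j(F_k)$ are bounded.

Let $\beta_j$ be a curve crossing $P_j$ and no other pants curve. Comparing $F$ with $\sum_l|t_l(F)|P_l$, property (D1) and homogeneity give
\[i(F,\beta_j)=|t_j(F)|\,i(P_j,\beta_j)+O\Big(\sum_lm_l(F)\Big).\]
So $t_j(F_k)$ is bounded for $j>s$. For $j\le s$, represent $\beta_j$ by vertical segments in the cylinder and fixed arcs outside it. This gives
\[|t_j(F_k)|\le M_j|\im\sqrt{a_j}|+C.\]
Thus $F_k'$ subconverges to a foliation $F^0$ on $S\setminus A$. By (D2), $i(F^0,\delta)\le i(V(q),\delta)$ for all curves $\delta$ in $S\setminus A$, so $\|F^0\|_Z^2\le\|q\|$ by \eqref{eq:duality}. Together with \eqref{eq:area}, these bounds give
\[R(F_k)\le\|q_k\|+o(1).\]

For the reverse inequality, apply what we have proved to the horizontal foliation $H_k=V(-q_k)$, obtaining $H^0$ and $R(H_k)\le\|q_k\|+o(1)$. Using (D2) twice,
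\[\|q_k\|=i(F_k,H_k)\le i(F_k',H_k')+\sum_{j\le s}\big(|t_j(F_k)|\,m_j(H_k)+m_j(F_k)\,|t_j(H_k)|\big).\]
The first term tends to $i(F^0,H^0)\le\|F^0\|_Z\|H^0\|_Z$. The Cauchy--Schwarz inequality now yields
\[\|q_k\|\le R(F_k)^{1/2}R(H_k)^{1/2}+o(1)\le R(F_k)^{1/2}\|q_k\|^{1/2}+o(1),\]
and hence $\|q_k\|\le R(F_k)+o(1)$.
\end{proof}

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorem \ref{th:formula}]
Given $A$, $Z$ and the $W_l$, define
\begin{equation}\label{eq:N0}
N_0(y)^2=\Big\|\sum_{l\le r}y_lW_l\Big\|_Z^2+\sum_{j\le s}y_{r+j}^2 .
\end{equation}
By (F1), the tuple $(W_1,\dots,W_r,\alpha_1,\dots,\alpha_s)$ lies in $\Pt_{r+s}$. Take $M_{j,k}=k$ and
\[F_k=\sum_l y_lW_l+\sqrt k\sum_j y_{r+j}\alpha_j.\]
The norms $\|F_k\|_{Z(M_k)}$ are bounded, since otherwise Proposition \ref{pr:thin} would fail for $F_k/\|F_k\|_{Z(M_k)}$. By the same proposition they converge to $N_0(y)$. So $N_0\in\Nm_{r+s}$, and every function of the form \eqref{eq:formula} lies in $\Cone$ by Proposition \ref{pr:supply}.

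Conversely, let $f=\lim\lambda_k\|\cdot\|_{X_k}$ with $\lambda_k\to0$, and arrange \eqref{eq:plumb}. For each curve $\gamma$, put $F_{\gamma,k}=\lambda_k\varphi_k^{-1}\gamma$, so that $\|F_{\gamma,k}\|_{Z(M_k)}\to f(\gamma)$. By a diagonal argument, we may assume that the conclusion of Proposition \ref{pr:thin} holds for all $\gamma$. Denote the resulting foliation on $S\setminus A$ by $L(\gamma)$.

For $j\le s$ we have $m_j(F_{\gamma,k})\to0$. Lemma \ref{le:coefficients}(1) gives integers $w_{j,k}$, independent of $\gamma$, with
\[t_j(F_{\gamma,k})=w_{j,k}\,m_j(F_{\gamma,k})+o(1).\]
Set $\psi_k=\varphi_k\prod_jT_{\alpha_j}^{w_{j,k}}$ and
\[G_{r+j,k}=\lambda_k\big(M_{j,k}+w_{j,k}^2/M_{j,k}\big)^{1/2}\,\psi_k\alpha_j ,\]
where $r$ is fixed below. Then
\begin{equation}\label{eq:almost}
f(\gamma)^2=\|L(\gamma)\|_Z^2+\sum_{j\le s}i(G_{r+j,k},\gamma)^2+o(1).
\end{equation}

The coordinates of $\lambda_k\psi_k^{-1}\gamma$ differ from those of $F_{\gamma,k}'$ by $o(1)$, so $\lambda_k\psi_k^{-1}\gamma\to L(\gamma)$. It follows that
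\[i(L(\gamma),L(\gamma'))=\lim\lambda_k^2\,i(\gamma,\gamma')=0.\]
Since the number of indecomposable components of a foliation is bounded, there is a foliation on $S\setminus A$, with components $W_1,\dots,W_r$, such that $L(\gamma)=\sum_lg_l(\gamma)W_l$ for all $\gamma$.

Apply Lemma \ref{le:coefficients}(2) to the sequences $\lambda_k\psi_k^{-1}\gamma$ and the foliation $\sum W_l+\sum\alpha_j$. We get weighted curves $D_{l,k}$, forming a multicurve together with $A$, such that $G_{l,k}=\lambda_k\psi_kD_{l,k}$ satisfies
\[i(G_{l,k},\gamma)\to g_l(\gamma)\qquad(l\le r).\]
The tuple $(G_{1,k},\dots,G_{r+s,k})$ is a weighted multicurve whose intersection numbers with each curve are bounded. It therefore subconverges to some $G\in\Pt_{r+s}$. Now \eqref{eq:almost} gives \eqref{eq:formula} for all curves, and hence for all foliations by continuity.
\end{proof}

\begin{corollary}\label{co:dense}
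Fix a pants decomposition $(\gamma_j)$. The functions $F\mapsto\|\sum_jw_j\,i(\varphi\gamma_j,F)\gamma_j\|_Y$, with $Y\in\T$, $\varphi\in\MCG(S)$ and $w_j>0$, are dense in $\Cone$. In particular, the limits of orbits of Dehn multitwists are dense in $\hbd$.
\end{corollary}

\begin{proof}
These functions lie in $\Cone$ by Proposition \ref{pr:supply}. After padding with zeros, every element of $\Cone$ is $N(i(G_1,\cdot),\dots,i(G_n,\cdot))$ with $N\in\Nm_n$ and $G\in\Pt_n$. Apply Lemma \ref{le:moves}(1) to $G$ and to the tuples used to approximate $N$. For the last statement, take the $w_j$ rational and use \eqref{eq:twist} with the multicurve $\varphi\gamma$ and the point $\varphi Y$.
\end{proof}

\section{Shape of the fibers}\label{se:fibers}

Let $\Nm_r^+$ be the set of $N\in\Nm_r$ that vanish only at the origin. Positive diagonal matrices act on it by precomposition.

\begin{lemma}\label{le:normalize}
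The map $(N,D)\mapsto N\circ D$ is a homeomorphism from $\Nm_r(h)\times(0,\infty)^r$ onto $\Nm_r^+$. Furthermore, $\Nm_r(h)$ is compact, and its elements satisfy $N(x)^2\le\sum x_j^2/h_j$.
\end{lemma}

\begin{proof}
Let $\Gamma(x)=\prod(x_j/h_j)^{h_j}$. For $N\in\Nm_r^+$, the ratio $N/\Gamma$ attains its minimum in the open orthant. After precomposing with a diagonal matrix, this minimum is $1$ and is attained at $h$. Then the convex function $N$ touches $\Gamma$ from above at $h$, so it lies above the tangent plane of $\Gamma$ there. This says that $N\in\Nm_r(h)$.

Conversely, if $N\in\Nm_r(h)$ then $N\ge\sum x_j\ge\Gamma$, and the second inequality is strict off the ray through $h$. So the minimizing ray is unique. It therefore depends continuously on $N\in\Nm_r^+$, which proves the first statement.

As a function of $u_j=x_j^2$, the function $N^2$ is concave and touches $(\sum\sqrt{u_j})^2$ from above at $u_j=h_j^2$. So it lies below the tangent plane $\sum u_j/h_j$. Compactness follows from this bound.
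\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fibers}]
Write $x(F)=(i(V_j,F))_j$. If $N\in\Nm_r(h)$, then $N\circ x\in\Cone$ by (F1) and Proposition \ref{pr:supply}. It satisfies \eqref{eq:bounds} by Lemma \ref{le:normalize}, so it lies in $\Pi^{-1}(q)$. The map $N\mapsto N\circ x$ is continuous, and it is injective by Lemma \ref{le:dense}. Since $\Nm_r(h)$ is compact, it remains to prove surjectivity.

Let $f\in\Pi^{-1}(q)$. By Theorem \ref{th:formula}, $f=N_0((i(G_l,\cdot))_l)$ with $N_0$ as in \eqref{eq:N0}. Each $i(G_l,\cdot)$ is bounded by a multiple of $f$, hence by a multiple of $i(V(q),\cdot)$. By (F3), $G_l=\sum_ja_{lj}V_j$ for a nonnegative matrix $a$. Thus $f=N\circ x$, where $N(y)=N_0(ay)$.

We claim that $N\in\Nm_r$. By Lemma \ref{le:moves}(2), $G$ is a limit of weighted multicurves $(G_{l,k})_l$ with weights tending to $0$. Lemma \ref{le:coefficients}(2) gives weighted multicurves $(D_{j,k})_j$ with $i(D_{j,k},G_{l,k})\to a_{lj}$. The function $f_k=N_0((i(G_{l,k},\cdot))_l)$ lies in $\Cone$, so it is a limit of rescaled functions $\|\cdot\|_X$. Therefore
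\[y\mapsto f_k\Big(\sum_jy_jD_{j,k}\Big)\]
belongs to $\Nm_r$. These functions converge to $N$, proving the claim.

Finally, \eqref{eq:bounds} and Lemma \ref{le:dense} give $N(y)\ge\sum y_j$ for all $y$, and $N(h)=f(H(q))=1$. So $N\in\Nm_r(h)$. By Lemma \ref{le:normalize}, $\Nm_r(h)$ is homeomorphic to the quotient of $\Nm_r^+$ by the diagonal group, which does not depend on $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:homotopy}]
Let $f\in\Pi^{-1}(q)$, and write $f=N\circ x$, $V=V(q)$ and $H=H(q)$. Let $J$ be the projection $Jy=(\sum y_j)h$. For $\tau\in[0,1]$ define
\[N_\tau=N\circ\big((1-\tau)I+\tau J\big),\qquad f_\tau=N_\tau\circ x .\]
For $\tau<1$ this matrix is $e^{\sigma(J-I)}$, where $e^{-\sigma}=1-\tau$. So $N_\tau\in\Nm_r$ by Lemma \ref{le:moves}(3), and the case $\tau=1$ follows by taking a limit. The matrix fixes $h$ and preserves the sum of the coordinates. Hence $N_\tau\in\Nm_r(h)$ and $f_\tau\in\Pi^{-1}(q)$. We have $f_0=f$ and $f_1=i(V,\cdot)$, and $f_\tau$ does not depend on $\tau$ when $f=i(V,\cdot)$.

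We must prove continuity in $(f,\tau)$, although the components of $V$ do not vary continuously. Let $K(f)$ be the set of foliations $\sum g_jV_j$ with $g\ge0$ and $g\cdot y\le N(y)$ for all $y\in\R_+^r$. It lies in the unit ball of $\|\cdot\|_o$ by \eqref{eq:duality}. Since $N$ is convex, homogeneous and nondecreasing, it is the maximum of these linear functions. Thus
\begin{equation}\label{eq:support}
f_\tau(F)=\max_{G\in K(f)}\big((1-\tau)\,i(G,F)+\tau\,i(V,F)\,i(G,H)\big).
\end{equation}

Suppose $f^k\to f$ and $\tau_k\to\tau$. By continuity of $\Pi$, the associated foliations $V^k$ and $H^k$ converge to $V$ and $H$. Along a subsequence, $K(f^k)$ converges in the Hausdorff topology to a compact set $K'$, and $f=\max_{G\in K'}i(G,\cdot)$. By (F3), the elements of $K'$ are nonnegative combinations $\sum g_jV_j$. The function $y\mapsto\max_{K'}g\cdot y$ agrees with $N$ on $x(\MF)$, hence everywhere by Lemma \ref{le:dense}. So \eqref{eq:support} remains true with $K'$ in place of $K(f)$. Passing to the limit in \eqref{eq:support} for $f^k$ gives $f^k_{\tau_k}\to f_\tau$, as required.

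The map $\Pi$ restricts to a homeomorphism on Thurston's sphere, so the remaining statements follow.
\end{proof}

\section{Dimension of the horoboundary}\label{se:dimension}

\subsection{The upper bound}
The main point is that tuples of non-intersecting foliations with nearby sums lie near a single subspace of half the dimension.

\begin{lemma}\label{le:covering}
Consider a possibly disconnected punctured surface whose space of measured foliations has dimension $2m>0$. The set of $r$-tuples of foliations on it with pairwise zero intersection numbers has Hausdorff dimension at most $mr+3m-1$.
\end{lemma}

\begin{proof}
Finitely many complete train tracks carry all foliations, and a track carrying $U=\sum U_j$ carries each $U_j$. Fix one track. Its weight space $\R^{2m}$ has Thurston's symplectic form $\omega$ \cite{PH}, and carried foliations satisfy $|\omega|\le C\,i$. Indeed, $\omega$ counts the crossings of two carried multicurves with signs, and the multicurves can be put in minimal position while remaining carried.

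Normalize $|U|=1$, and cover the unit sphere by $O(\varepsilon^{-2(2m-1)})$ patches of diameter $\varepsilon^2$. If two tuples have sums $U,U'$ in the same patch, then (D1) gives
\[i(U_j,U_l')\le i(U,U')\le C\varepsilon^2.\]
Let $K$ be the symmetric convex hull of all entries of tuples with sum in this patch. Then $|\omega|\le C\varepsilon^2$ on $K\times K$.

No subspace of dimension $m+1$ is isotropic, so by compactness the norm of $\omega$ on such subspaces is bounded below. The $(m+1)$st semi-axis of the John ellipsoid of $K$ is therefore $O(\varepsilon)$. Hence $K$ lies within $O(\varepsilon)$ of a subspace of dimension $m$.

Up to an error $O(\varepsilon)$, there are thus $O(\varepsilon^{-m(r-1)})$ choices for $U_1,\dots,U_{r-1}$ in each patch, and they determine $U_r$. The normalized tuples have dimension at most $4m-2+m(r-1)$. Scaling adds one.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:dimension}]
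By Lemma \ref{le:normalize} and the proof of Theorem \ref{th:fibers}, every $N\in\Nm_r^+$ has the form
\[N(y)^2=\Big\|\sum_jy_jU_j\Big\|_Z^2+|By|^2 .\]
Here $Z$ has $s$ nodes, $U$ is a tuple as in Lemma \ref{le:covering} with $m=n-s$, and $B$ is an $s\times r$ matrix. By \eqref{eq:duality} and (D1), the restriction of $N$ to the unit simplex is a locally Lipschitz function of $(Z,U,B)$ in the supremum norm. For $m>0$, these parameters have Hausdorff dimension at most
\[2m+(mr+3m-1)+sr\le nr+5n-1,\]
and for $m=0$ they have dimension $nr$. Topological dimension is at most Hausdorff dimension, so $\dim\Nm_r^+\le nr+5n-1$.

Multiplying a compact metric space by an interval raises its dimension by one. Lemma \ref{le:normalize} therefore gives
\[\dim\Nm_r(h)\le nr+5n-1-r\le n^2+4n-1.\]
By Hurewicz's theorem on dimension-lowering maps \cite{HW}, applied to $\Pi$, we obtain $\dim\hbd\le(2n-1)+(n^2+4n-1)$.
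\end{proof}

\subsection{The lower bound}
Fix a pants decomposition $(\gamma_l)$ in which no pair of pants is glued to itself; one exists because $n\ge2$. Put
\[N_Y(x)=\Big\|\sum_l x_l\gamma_l\Big\|_Y.\]

\begin{proposition}\label{pr:rigid}
For $Y$ in a dense subset of $\T$ the following holds. Distinct pairs $(R,Y')$ close to $(I,Y)$, with $R$ a nonnegative $n\times n$ matrix, give distinct functions $N_{Y'}\circ R$.
\end{proposition}

\begin{proof}
We first reduce to an infinitesimal statement, and then verify it near a maximally noded surface.

\emph{Reduction.} Let $E(Y,x)=N_Y(x)^2$. For $x>0$, let $q$ be the Jenkins--Strebel differential on $Y$ with horizontal cylinders of heights $x_l$ about the $\gamma_l$. Denote their circumferences by $c_l$ and their twists by $\theta_l$. The map $(c,x,\theta)\mapsto(Y,x)$ is a homeomorphism onto $\T\times(0,\infty)^n$ \cite{Strebel,HM}.

The \emph{walls} are the hyperplanes on which one circumference of a pair of pants equals the sum of the other two, where a marked point has circumference $0$. Off the walls, $q$ has simple zeros and has simple poles at all marked points. There $(c,x,\theta)$ are period coordinates, and the map above is a real analytic local diffeomorphism \cite{HM}. So $E=\sum c_lx_l$ is real analytic on the image of each chamber. These images are open and connected, and their union is dense.

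Consider the analytic map
\[\Theta(Y,x)=\big((x_j\,\partial E/\partial x_l)_{j,l},\ \partial_YE\big)\in\R^{n^2}\oplus T_Y^*\T .\]
Call $(Y,x)$ \emph{good} if the values $\Theta(Y,x')$, for $x'$ in any neighborhood of $x$, span this space. In that case choose $n^2+2n$ points $x^a$ whose values form a basis. By the inverse function theorem, $(R,Y')\mapsto(E(Y',Rx^a))_a$ is injective near $(I,Y)$, so $Y$ has the required property. Goodness means that the $x$-derivatives of $\Theta$ of all orders span, so it fails on an analytic subset. It therefore suffices to find one good point in the image of each chamber.

\emph{Expansions.} Fix a small ball $\mathcal B$ of vectors $c$ whose closure lies in a chamber. Plumb thrice-punctured spheres according to $(\gamma_l)$ by the equations $\zeta\zeta'=t$, where
\[t=e^{-2\pi M+\ii\pi/4}\]
and $M$ is large. Call the result $Y(t)$. In the $l$th cylinder a quadratic differential has the form
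\[\Big(a_l+\sum_{k\ge1}\big(\eta_k\zeta^k+\eta_k'\zeta'^k\big)\Big)\Big(\frac{d\zeta}{2\pi\ii\zeta}\Big)^2 .\]
For small $t$ the $a_l$ are linear coordinates on the space of quadratic differentials. The differential depends holomorphically on $(t,a)$, including at $t=0$ \cite{Masur}.

The period $c_l$ of its square root around $\gamma_l$ equals $\sqrt{a_l}$ at $t=0$. So for small $t$ we can prescribe any $c\in\mathcal B$. Since these periods are real, each cylinder contains closed horizontal trajectories. Their complement is a union of pairs of pants, so the differential is the Jenkins--Strebel differential with circumferences $c$. Expanding the square root gives
\begin{equation}\label{eq:period}
a_l=c_l^2+\frac{t\,\eta_1\eta_1'}{2c_l^2}+O(t^2).
\end{equation}

At $t=0$, on a sphere with circumferences $c_l,c',c''$ at $z=0,1,\infty$, the differential is
\begin{equation}\label{eq:pants}
\frac{c_l^2(1-z)+c'^2z+c''^2z(z-1)}{(1-z)^2}\Big(\frac{dz}{2\pi\ii z}\Big)^2 .
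\end{equation}
If this side is not a twice-marked disk, take $\zeta$ to be a positive multiple of $z$. At $t=0$, the coefficient $\eta_1$ is then a positive multiple of $c_l^2+c'^2-c''^2$. By our choice of pants decomposition, this does not vanish identically on $c_l=0$.

If the side is a twice-marked disk, write it as the quotient of the sphere by $\xi\mapsto1/\xi$, and take $\zeta=\xi/\kappa$ with $\kappa>0$ small. Invariance under the involution gives $\eta_k=\kappa^{2k}t^k\eta_k'$ exactly. In this case the correction in \eqref{eq:period} becomes
\[\kappa^2t^2\eta_1'^2/(2c_l^2)+O(t^3).\]
The other side is not a twice-marked disk, because $n\ge2$. In all cases we obtain
\begin{equation}\label{eq:a}
a_l=c_l^2+t^{k_l}\big(\Psi_l(c)+O(t)\big),\qquad k_l\in\{1,2\},
\end{equation}
where $\Psi_l$ is a real rational function with a pole along $c_l=0$ and no other poles.

To find the heights, integrate the square root across the $l$th cylinder between two critical points. The critical points converge as $t\to0$, and the terms $\eta_k\zeta^k$ and $\eta_k'\zeta'^k$ decay exponentially into the cylinder. Thus
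\begin{equation}\label{eq:x}
x_l=Mc_l+\psi_l(c)+o(1),\qquad\psi_l(c)=\frac{c_l}{2\pi}(\log\rho_l+\log\rho_l'),
\end{equation}
where $\rho_l,\rho_l'$ are the conformal radii of the punctured disk domains of the limiting differentials on the two sides of the node. These radii are classical \cite{Kolbina}. Integrating the square root of \eqref{eq:pants} gives, up to a constant multiple of $c_l$ due to the choice of coordinate,
\[c_l\log\rho_l=2c_l\log(2c_l)-\frac12\sum_{\pm,\pm}(c_l\pm c'\pm c'')\log|c_l\pm c'\pm c''| .\]
For a twice-marked disk this is linear in $c_l$. On any other side, each of the four linear forms involves at least two variables. Consequently $\log c_l$ occurs in $\psi_l$ with coefficient a positive multiple of $c_l$, and does not occur in $\psi_j$ for $j\ne l$.

\emph{Independence.} We have $\partial E/\partial x_l=2c_l$. By Gardiner's formula, $\partial_YE$ is a fixed nonzero multiple of $q$, under the usual identification of the cotangent space. If $Y(t)$ has no good point with $c\in\mathcal B$, then by analyticity there is a nontrivial relation
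\begin{equation}\label{eq:relation}
c^{\mathsf T}\Lambda x+\sum_lB_l\re a_l+\sum_lC_l\im a_l=0\qquad\text{for all }c\in\mathcal B,
\end{equation}
with $\Lambda$ a real matrix and $B,C$ real vectors. Suppose this happens along a sequence $M\to\infty$.

Put $C_l'=C_l\im(t^{k_l})$, and note that $\im(t^{k_l})$ is comparable to $|t|^{k_l}$. The functions $c_l^2$ are linearly independent, so for large $M$ the pair $(\Lambda,C')$ is nonzero. Normalize it to have norm $1$, and pass to a subsequence along which it converges. Then \eqref{eq:a}, \eqref{eq:x} and \eqref{eq:relation} give $B=O(M)$. Since $Mt\to0$, they also show that
\[c^{\mathsf T}\Lambda\psi(c)+\sum_lC_l'\Psi_l(c)\]
differs by $o(1)$ from a quadratic polynomial. For the limiting pair $(\Lambda,C')$, it is therefore a quadratic polynomial on $\mathcal B$.

The constant $1$ and the logarithms of pairwise non-proportional linear forms are linearly independent over the rational functions, as their monodromy shows. The coefficient of $\log c_l$ gives $(c^{\mathsf T}\Lambda)_l=0$ for all $c$ and $l$, so $\Lambda=0$. The poles of the $\Psi_l$ then give $C'=0$, a contradiction.
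\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:dimension}]
By Corollary \ref{co:dense}, the open cone over $O$ contains a function $N_Y\circ x$, where $x(F)=(w_l\,i(\varphi\gamma_l,F))_l$ and $w_l>0$. After a small perturbation, $Y$ is as in Proposition \ref{pr:rigid}.

The matrices $R=e^Q$, with $Q$ small and having positive off-diagonal entries, form an open set accumulating at $I$. For these $R$, the functions $N_{Y'}\circ R\circ x$ lie in $\Cone$, by Lemma \ref{le:moves}(3) and Proposition \ref{pr:supply}. They are distinct for distinct $(R,Y')$ near $(I,Y)$, by Proposition \ref{pr:rigid} and Lemma \ref{le:dense}. So the cone $O\times(0,\infty)$ contains a cube of dimension $n^2+2n$, and $\dim O\ge n^2+2n-1$.
\end{proof}

\section{Topology of the compactification}\label{se:topology}

\begin{proof}[Proof of Theorem \ref{th:notball}]
The map $\Pi$ is a surjection from a compact space onto a closed ball, and its fibers are contractible. The first statement follows from the Vietoris--Begle theorem.

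Let $Y$ be as in Proposition \ref{pr:rigid}, and let $\varphi=\prod_lT_{\gamma_l}^{-1}$. Write $f_{Y'}\in\hbd$ for the normalization of $N_{Y'}((i(\gamma_l,\cdot))_l)$. By \eqref{eq:twist}, we have $\varphi^kY_k\to f_{Y'}$ whenever $Y_k\to Y'$.

Apply Proposition \ref{pr:rigid} to scalar matrices. It gives a small closed ball $K\subset\T$ about $Y$ with $f_{Y'}\ne f_Y$ for all $Y'\in\partial K$. By compactness, some neighborhood $U$ of $f_Y$ in $\hbc$ is disjoint from $\varphi^k\partial K$ for all large $k$. The set $U\cap\varphi^kK$ is then open and closed in $U$. It does not contain $f_Y$, but it contains $\varphi^kY$, which converges to $f_Y$. So no neighborhood of $f_Y$ inside $U$ is connected, and $\hbc$ is not locally connected.

Finally, suppose that the fundamental cycle of Thurston's sphere bounds a singular chain in $\hbc$. The image of this chain under $\Pi$ has the boundary sphere of the visual ball as its boundary, so it covers every interior point. Since $\Pi$ is one-to-one over $\T$, the support of the original chain contains $\T$. Being compact, the support is all of $\hbc$. Thus $\hbc$ is a continuous Hausdorff image of a finite disjoint union of simplices. Such a space is locally connected, which is a contradiction.
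\end{proof}

\end{document}
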